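# Large-data modified scattering in the charge class for the Maxwell–Dirac–Thirring–Gross–Neveu system in one space dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Selberg proved that the Maxwell–Dirac–Thirring–Gross–Neveu system on $\mathbb R^{1+1}$ is globally well posed for spinor data in the critical space $L^2$. We determine the long-time behaviour of all these solutions. If the electromagnetic coupling is nonzero, then for every mass and all cubic couplings the spinor converges in $L^2$, after an explicit phase correction, to two waves travelling at the speed of light. No smallness, additional regularity or spatial decay is assumed. In particular, an arbitrarily weak electromagnetic coupling destroys all solitons and breathers. The main tool is a tunnelling estimate for the Dirac equation in a rough electric field that is uniform in the size of the domain.

## 1. Introduction

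With time $t$ and space variable $z$, the system is

$$
\begin{aligned}
(\partial_t+\partial_z)u&=-imv+i\lambda_1(A_0+A_1)u+\mathcal N_1,\\
(\partial_t-\partial_z)v&=-imu+i\lambda_1(A_0-A_1)v+\mathcal N_2,\\
\Box A_0=-\lambda_1(|u|^2+|v|^2),&\qquad \Box A_1=\lambda_1(|u|^2-|v|^2),\qquad \partial_tA_0=\partial_zA_1 .
\end{aligned}\tag{1}
$$

Here $\Box=\partial_t^2-\partial_z^2$, $m\ge0$, $\lambda_j\in\mathbb R$, and

$$
\mathcal N_1=2i\lambda_2|v|^2u+2i\lambda_3\operatorname{Re}(u\bar v)v,\qquad
\mathcal N_2=2i\lambda_2|u|^2v+2i\lambda_3\operatorname{Re}(u\bar v)u .
$$

We write $\psi=(u,v)$, $\rho=|u|^2+|v|^2$ and $E=\partial_zA_0-\partial_tA_1$. The space of bounded continuous real functions is denoted $BC$.

### Previous results

**Theorem** (Selberg [14, Theorems 1 and 2]). *Let the initial values of $u,v$ lie in $L^2(\mathbb R)$, let those of $A_0,A_1,E$ lie in $BC(\mathbb R)$, and assume the Gauss law $\partial_zE=\lambda_1\rho$ at $t=0$. Then (1) has a global solution with $u,v\in C(\mathbb R;L^2)$ and $A_0,A_1,E\in C(\mathbb R;BC)$. The charge $Q=\int\rho\,dz$ is conserved. On each bounded time interval,*

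$$
|u(t,z)|\le h_1(z-t),\qquad |v(t,z)|\le h_2(z+t)\qquad\text{for some }h_1,h_2\in L^2_{\rm loc}.\tag{2}
$$

In [14] the couplings are set to $1$ for notational convenience only. The theorem extends results of Chadam [4], Delgado [6], Candy [1] and Huh–Moon [13]. Selberg and Tesfahun [15, 16] later showed that the Maxwell–Dirac and Thirring equations are ill posed in $L^p$ for $p<2$, and that Maxwell–Dirac is ill posed in $H^s$ for $s<0$.

Much less is known about large times.

* For the one-dimensional Maxwell–Dirac equations, Glassey and Chadam [8] proved that solutions are not asymptotically free and that there are no nontrivial stationary solutions.
* For $m=0$, Huh [11] integrated Maxwell–Dirac explicitly, and Zhang and Zhao [18] proved convergence to travelling waves for cubic equations without a field.
* For the massive Thirring model without a field, Candy and Lindblad [3] proved modified scattering for small, regular, localised data. He, Liu and Qu [19] obtained soliton resolution using complete integrability. See [10, 2] for further decay and scattering results on nonlinear Dirac equations without a field.
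* In three space dimensions, modified scattering for the massive Maxwell–Dirac system is known for small data, by Herr, Ifrim and Spitz [9] and Cho and Lee [20].

To my knowledge, the asymptotic behaviour of (1) with $m>0$ and $\lambda_1\ne0$ has not been determined before, even for small smooth data and $\lambda_2=\lambda_3=0$.

### New results

Define

$$
q_\pm(t,z)=2\lambda_1\int_0^tE(s,z\pm s)\,ds,
$$

$$
\Phi_\pm(t,z)=\int_0^t\Big[\lambda_1(A_0\pm A_1)(s,z\pm s)\mp\frac{m^2q_\pm(s,z)}{1+q_\pm(s,z)^2}\Big]ds .
$$

**Theorem 1.** *Let $\lambda_1\neq0$, and let $m\ge0$ and $\lambda_2,\lambda_3\in\mathbb R$ be arbitrary. For every solution given by Selberg's theorem there are $U,V\in L^2(\mathbb R)$ with $\|U\|_2^2+\|V\|_2^2=Q$ such that, as $t\to+\infty$,*

$$
e^{-i\Phi_+(t,z)}u(t,z+t)\to U(z),\qquad e^{-i\Phi_-(t,z)}v(t,z-t)\to V(z)\qquad\text{in }L^2(\mathbb R).
$$

*The same holds as $t\to-\infty$, with another pair of profiles.*

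**Corollary 2.** *Under the same hypotheses:*

1. *All the charge stays near the light cone:*
$$\lim_{r\to\infty}\ \sup_{t\in\mathbb R}\int_{||z|-|t||>r}\rho(t,z)\,dz=0.$$
*In particular, there are no nonzero solitary waves or breathers of finite charge with speed less than $1$.*
2. *The charge does not concentrate, even in infinite time:*
$$\lim_{T\to0}\ \sup_{t,z_0\in\mathbb R}\int_{z_0}^{z_0+T}\rho(t,z)\,dz=0.$$
3. *Uniformly in $z$, as $t\to+\infty$,*
$$E(t,z)=E(0,-\infty)+\lambda_1\int_{-\infty}^{z-t}|U|^2+\lambda_1\int_{-\infty}^{z+t}|V|^2+o(1).$$

The local charge in part 2 is the quantity that governs the existence time in [14]. The bound proved there carries a factor growing exponentially in $t$.

The hypothesis $\lambda_1\ne0$ cannot be dropped, since the massive Thirring model has standing waves. We do not claim a rate of convergence, and we do not characterise which pairs $(U,V)$ occur.

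### Method

The electric field is monotone along null lines, and its increments are the charge fluxes. This is a form of the local charge identity used by Huh [12] and Selberg [14]. In a constant nonzero field, a definite fraction of any wave tunnels through the mass gap. This is the Sauter, or Landau–Zener, effect.

Theorem 3 below shows that this lower bound persists on arbitrarily large null rectangles when the field has small variation. The problem is not perturbative, and we argue by induction on the area. One step resembles a Combes–Thomas estimate [5], and another resembles Enss's splitting into incoming and outgoing waves [7]. The cubic terms are controlled through $\iint|u|^2|v|^2$, a quantity familiar from the Bony-type functionals used in [17]. Monotonicity of the field then forces all the charge to reach null infinity.

## 2. A linear estimate on null rectangles

### 2.1. Setting

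Let $R=J\times I=[x_0,x_1]\times[y_0,y_1]$. Let $a,b$ be real continuous functions such that the distribution $F=b_x-a_y$ is continuous. Consider

$$
u_x=iau-imv,\qquad v_y=ibv-imu .\tag{3}
$$

Solutions are understood to have the following regularity.

**(R)** The function $u$ is absolutely continuous in $x$ for almost every $y$, and $\sup_x|u|\in L^2(I)$. The function $v$ is absolutely continuous in $y$ for almost every $x$, and $\sup_y|v|\in L^2(J)$.

Unlabelled norms are $L^2$ norms or operator norms.

A *staircase* $\gamma$ is a path from $(x_0,y_0)$ to $(x_1,y_1)$ made of finitely many rightward and upward segments. The vertical segments give a trace $u|_\gamma\in L^2(I)$, and the horizontal segments give a trace $v|_\gamma\in L^2(J)$. Put

$$
\|\psi\|_\gamma^2=\|u|_\gamma\|^2+\|v|_\gamma\|^2,\qquad \|\psi\|_*=\sup_\gamma\|\psi\|_\gamma .
$$

The two extreme staircases are $LT$ (left side, then top) and $BR$ (bottom, then right side). Projecting $\gamma$ coordinatewise onto a subrectangle gives the *induced* staircase there.

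One can prescribe $u$ on either vertical side and $v$ on either horizontal side. Then (3) is a Volterra system with a unique solution. Solving cell by cell, one can also prescribe arbitrary $L^2$ traces on any staircase. The pair $(u(x_0,\cdot),v(\cdot,y_0))$ is called the *incoming data*.

Two solutions satisfy

$$
\partial_x(u\bar{\tilde u})+\partial_y(v\bar{\tilde v})=0 .\tag{4}
$$

Hence the form $[\psi,\tilde\psi]_\gamma=\int_\gamma (u\bar{\tilde u}\,dy-v\bar{\tilde v}\,dx)$ does not depend on $\gamma$.

For $0<\delta\le\frac12$, call $F$ *$\delta$-admissible* if $\big||F|-1\big|\le\delta$ and $F$ has variation at most $\delta$ on each horizontal and each vertical segment of $R$.

**Theorem 3.** *For every $m\ge0$ there are $\delta_*>0$ and $C_*<\infty$ with the following property. For every rectangle, every $\delta_*$-admissible field, every solution of (3) and any two staircases,*

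$$\|\psi\|_\gamma\le C_*\|\psi\|_{\gamma'}.$$

In this section, implicit constants depend only on $m$. Besides translations, we use the following symmetries. They preserve areas, admissibility and the norms of traces.

* *Gauge changes* $\psi\mapsto e^{i\chi}\psi$. For any $x_*\in J$ we can arrange $a=0$ and $b=\int_{x_*}^xF\,dx'$. We call this the *normal gauge at $x_*$*.
* *Exchange* of $(x,u,a)$ with $(y,v,b)$.
* *Conjugation* $(u,v,a,b)\mapsto(\bar u,-\bar v,-a,-b)$. It changes the sign of $F$, so we may always assume $F>0$.
* *Reversal* $(u,v,a,b)\mapsto(u,-v,-a,-b)(-x,-y)$. It preserves the sign of $F$.
* *Boosts* $(u,v,a,b)\mapsto(\xi^{-1/2}u,\xi^{1/2}v,\xi a,\xi^{-1}b)(\xi x,y/\xi)$, for $\xi>0$.

For the solution with incoming data $(f,0)$, set

$$
\mathcal U_\gamma f=u|_\gamma,\qquad \mathcal V_\gamma f=v|_\gamma,\qquad \mathcal Tf=u(x_1,\cdot).
$$

By (4),

$$
\mathcal V_\gamma^*\mathcal V_\gamma=\mathcal U_\gamma^*\mathcal U_\gamma-\mathcal T^*\mathcal T,\qquad
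\|\mathcal V_{LT}f\|^2+\|\mathcal Tf\|^2=\|f\|^2.\tag{5}
$$

Also $|v(x,y)|\le m\int_I|u(x,y')|\,dy'\le m|I|^{1/2}\|f\|$. Thus $\mathcal V_\gamma$ maps $L^2$ boundedly into $L^\infty(J)$. It is therefore Hilbert–Schmidt, and $\|\mathcal V_\gamma\|\le m|R|^{1/2}$.

For fixed $\delta$, let $r_1(N)$ be the supremum of $\|\mathcal V_\gamma\|$ over all rectangles of area at most $N$, all smooth $\delta$-admissible fields and all staircases. Let $r_2(N)$ be the same supremum restricted to $\gamma=LT$. Put

$$\sigma(N)=\max(1,r_1(N)).$$

We write $\sigma$ for $\sigma(N)$ when $|R|\le N$. By (5), $\|\mathcal U_\gamma\|\le\sqrt2\,\sigma$.

Suppose forcing terms $G_1,G_2$ are added to the two equations in (3), and the incoming data are $(f,g)$. Put

$$\mathcal D=\|f\|+\|g\|+\|G_1\|_{L^1_xL^2_y}+\|G_2\|_{L^1_yL^2_x}.$$

Then

$$
\sup_x\|u(x,\cdot)\|+\sup_y\|v(\cdot,y)\|\lesssim\mathcal D,\qquad \|\psi\|_*\lesssim\sigma\mathcal D.\tag{6}
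$$

Without forcing, this follows from (4), (5) and exchange. By Duhamel's formula, $G_2$ contributes the integral over $y'$ of the solutions on $J\times[y',y_1]$ with incoming data $(0,G_2(\cdot,y'))$. The term $G_1$ is treated in the same way, and Minkowski's inequality gives (6).

Any admissible $F$ is a uniform limit of smooth admissible fields: extend it by nearest-point projection onto $R$, and mollify. On a fixed rectangle, the corresponding solutions in normal gauge and their traces converge. So in the rest of this section we may assume that $F$ is smooth.

### 2.2. Decay for regular data

**Lemma 4.** *There is $\delta_0=\delta_0(m)>0$ such that the following holds for $\delta\le\delta_0$. Let $J=[0,L]$, let $F>0$ be $\delta$-admissible, and take*

$$a=0,\qquad b=p:=1+\int_0^xF\,dx'.$$

*Let $\psi$ have incoming data $(H,0)$ with $H$ smooth, and put $B=\|H\|_\infty+\|H'\|$. Then for $d\geq 0$,*

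$$
\|1_{x\ge d}\,v|_\gamma\|\lesssim\sigma B(1+d)^{-3/8}.\tag{7}
$$

*The factor $\sigma$ can be omitted if $\gamma=LT$. Moreover, with $\theta=m^2\int_0^x p^{-1}dx'$ and $0\le X\le X'\le L$,*

$$
\|(e^{i\theta}u)(X',\cdot)-(e^{i\theta}u)(X,\cdot)\|^2\lesssim(1+|I|^{1/2})B^2(1+X)^{-1/4}.\tag{8}
$$

*Proof.* The equations give

$$
v=\frac{mu-iv_y}{p},\qquad \partial_x(e^{i\theta}u)=-\frac{m e^{i\theta}v_y}{p}.\tag{9}
$$

For $k\ge0$ let $J_k=\{x\in J:2^k\le1+x<2^{k+1}\}$. On $J_k$ we have $p\approx2^k$, and admissibility gives

$$
\int_I\sup_{x\in J_k}|p_y|\,dy\le\delta\,2^{k+1}.\tag{10}
$$

Set

$$Z_k=2^{-k/2}\sup_y\|v_y(\cdot,y)\|_{L^2(J_k)},\qquad \Sigma_k=B+\sum_{j\le k}Z_j,\qquad \Sigma_{-1}=B.$$

By (9) and Cauchy–Schwarz,

$$
\sup_{J_k\times I}|u|\lesssim\Sigma_k,\qquad \sup_y\|v(\cdot,y)\|_{L^2(J_k)}\lesssim2^{-k/2}\Sigma_k.\tag{11}
$$

The pair $(u_y,v_y)$ solves (3) with forcing $G_2=ip_yv$ and incoming data $(H',-imH(y_0))$. By (10) and (11), on $(J_0\cup\dots\cup J_k)\times I$ this problem has

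$$
\mathcal D\lesssim2^{k/2}B+\delta\sum_{j\le k}2^{j/2}\Sigma_j\lesssim2^{k/2}(B+\delta\Sigma_k).
$$

So (6) gives $\Sigma_k-\Sigma_{k-1}=Z_k\le C(B+\delta\Sigma_k)$. Choose $\delta_0$ with $1-C\delta_0\ge2^{-1/8}$. Then $\Sigma_k\lesssim2^{k/8}B$. Using (6) again,

$$
\sup_{x\in J_k}\|u_y(x,\cdot)\|\lesssim2^{5k/8}B,\qquad \|1_{J_k}v_y|_\gamma\|\lesssim\sigma2^{5k/8}B.\tag{12}
$$

The first formula in (9) now gives $\|1_{J_k}v|_\gamma\|\lesssim\sigma2^{-3k/8}B$. On the top side, (11) gives the same bound without $\sigma$. Summing over $k$ proves (7).

For (8), let $w=e^{i\theta}u$ and $X\in J_k$. By (9),

$$
\langle w(X')-w(X),w(X)\rangle=-m\int_X^{X'}\!\!\int_Iv_y\,\Gamma\,dy\,dx,\qquad
\Gamma=\frac{e^{i\theta(x,y)-i\theta(X,y)}\,\overline{u(X,y)}}{p(x,y)} .
$$

By (10),

$$\int_I\sup_{J_j}|\theta_y|\,dy\lesssim j+1,\qquad \int_I\sup_{J_j}|\partial_yp^{-1}|\,dy\lesssim2^{-j}.$$

Together with (11) and (12), this gives, for $j\ge k$,

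$$
\sup_{J_j\times I}|\Gamma|+\int_I\sup_{J_j}|\Gamma_y|\,dy\lesssim2^{-j}B\big((j+1)2^{k/8}+|I|^{1/2}2^{5k/8}\big).
$$

Also $\sup_y\|v(\cdot,y)\|_{L^1(J_j)}\lesssim2^{j/8}B$. Integrate by parts in $y$ and sum over $j\ge k$. The inner product is then $O\big((1+|I|^{1/2})B^22^{-k/4}\big)$. Finally, $\|w(X')\|\le\|w(X)\|$ by (5), so

$$\|w(X')-w(X)\|^2\le2|\langle w(X')-w(X),w(X)\rangle|.$$

This proves (8). ∎

From now on, $\delta\le\delta_0$.

### 2.3. Frequency bounds and almost locality

For $S\subset\mathbb R$, let $P_S$ be the orthogonal Fourier projection in $L^2(\mathbb R)$ onto the modes $e^{-i\xi y}$ with $\xi\in S$. Functions on $I$ are extended by zero, and $P_S\phi$ is restricted to $I$ when it is used as data.

**Lemma 5.** *Let $J=[0,L]$ and $F>0$, and use the normal gauge at $0$. Let $\|\phi\|\le1$ and $\mu>0$.*

*(a) If $S\subset\{|\xi|\ge\mu\}$ and $\mu\ge L$, then $\|\mathcal V_\gamma P_S\phi\|\lesssim\sigma(L/\mu)^{1/2}$.*

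*(b) If $S\subset[-\mu,\mu]$ and $d>0$, then $\|1_{x\ge d}\mathcal V_\gamma P_S\phi\|\lesssim\sigma(\mu/d)^{3/8}$.*

*(c) If $S\subset[\mu,\infty)$ is an interval of length at most $\beta$, then*

$$
\|\mathcal V_\gamma P_S\phi\|\lesssim\sigma\big(\mu^{-1/2}\|P_S\phi\|_{L^\infty(\mathbb R)}+\mu^{-1}\beta\|P_S\phi\|_{L^2(\mathbb R)}\big).
$$

*In each case $\sigma$ can be omitted if $\gamma=LT$.*

*Proof.* (a) Write $P_S\phi=H'$ with $\|H\|\le\mu^{-1}$ and $\|H\|_\infty\lesssim\mu^{-1/2}$. The pair $(H'-ibH,\,-imH)$ solves (3) with forcing $G_1=(m^2-iF)H$ and incoming data $(H',-imH(y_0))$. Apply (6) to its difference from the true solution. This gives

$$\|\mathcal V_\gamma P_S\phi\|\lesssim\sigma\big(L\|H\|+L^{1/2}\|H\|_\infty\big),$$

which proves (a).

For the other parts, consider data $e^{-i\xi y}H(y)$ with $\xi>0$. Removing the exponential is a gauge change that replaces $b$ by $\xi+b$. A boost then reduces to Lemma 4, and

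$$
\|1_{x\ge d}\mathcal V_\gamma(e^{-i\xi y}H)\|\lesssim\sigma\big(\xi^{-1/2}\|H\|_\infty+\xi^{-1}\|H'\|\big)(1+d/\xi)^{-3/8}.
$$

Take $H=e^{i\xi y}P_S\phi$. For (b), choose $\xi=\mu$ and use $\|H\|_\infty\lesssim\mu^{1/2}$ and $\|H'\|\le2\mu$. For (c), choose $\xi\in S$ and $d=0$. ∎

The *backward solution* from $\phi$ is the solution with $u=\phi$ on the right side and $v=0$ on the top. By reversal, Lemma 5 also holds for backward solutions, in the normal gauge at the right side. In that version $S$ is replaced by $-S$, the distance $d$ is measured from the right side, and $\sigma$ can be omitted for the trace on the bottom.

**Lemma 6.** *Let $I_0$ be an interval of length $\ell$, let $M\ge1$, and let $I_1$ be the $M\ell$-neighbourhood of $I_0$. Then*

$$
\|1_{I\setminus I_1}\,\mathcal U_\gamma1_{I_0}\|+\|1_{I_0}\,\mathcal U_\gamma1_{I\setminus I_1}\|\lesssim\sigma M^{-1/8}.
$$

*The same holds for $\mathcal T$, without the factor $\sigma$.*

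*Proof.* By exchange, we may instead consider the map $g\mapsto v|_\gamma$ for incoming data $(0,g)$ with $\|g\|=1$. Now $I_0$ and $I_1$ are intervals on the $x$-axis, and $\mathcal T$ corresponds to $\gamma=LT$. We may assume $F>0$.

Put $\mu=M^{1/2}\ell$, $P_{\rm lo}=P_{[-\mu,\mu]}$ and $P_{\rm hi}=1-P_{\rm lo}$. For $x_*\in J$, identity (4) gives

$$
\langle u(x_*,\cdot),\phi\rangle=\int_{x_0}^{x_*}g(x)\,\overline{v^\phi(x,y_0)}\,dx,\tag{13}
$$

where $(u^\phi,v^\phi)$ is the backward solution from $\phi$ on $[x_0,x_*]\times I$. We use the normal gauge at $x_*$.

First let $g$ be supported in $I_0$. The solution vanishes to the left of $I_0$. Let $x_*$ be the right endpoint of $I_0$; if $x_*\notin J$ there is nothing to prove. By (13) and the backward form of Lemma 5(a) on $(I_0\cap J)\times I$,

$$\|P_{\rm hi}u(x_*,\cdot)\|_{L^2(I)}\lesssim M^{-1/4}.$$

To the right of $x_*$, the solution has incoming data $(u(x_*,\cdot),0)$. Apply (6) to the high-frequency part and Lemma 5(b) to the low-frequency part. This gives

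$$\|1_{x\ge x_*+M\ell}\,v|_\gamma\|\lesssim\sigma(M^{-1/4}+M^{-3/16}).$$

Next let $g$ vanish on $I_1$. The part of $g$ to the right of $I_1$ does not affect the solution over $I_0$. Let $x_*$ be the left endpoint of $I_0$; again we may assume $x_*\in J$. By (13) and the backward form of Lemma 5(b),

$$\|P_{\rm lo}u(x_*,\cdot)\|_{L^2(I)}\lesssim M^{-3/16}.$$

On $(I_0\cap J)\times I$, apply (6) to the low-frequency part and Lemma 5(a) to the high-frequency part. This gives $\|1_{I_0}v|_\gamma\|\lesssim\sigma(M^{-3/16}+M^{-1/4})$. ∎

### 2.4. Induction on the area

**Proposition 7.** *There is $N_0=N_0(m)$ such that the following holds for all $\delta\le\delta_0$ and $N\ge N_0$. With $n=\log N$, $\sigma=\sigma(N)$, and $r$ equal to either $r_1$ or $r_2$,*

$$
r(N)^2\le\max\big\{r(N^{3/4})^2+\sigma^2n^{-1/2},\ \ r(2N/3)^2+\sigma^2n^{-2}\big\}.
$$

*Proof.* Take a rectangle, a field and a staircase from the definition of $r(N)$. Induced staircases on subrectangles belong to the same class. By symmetry, assume $J=[0,1]$, $|I|\le N$ and $F>0$.

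Let $s=\|\mathcal V_\gamma\|\le\sigma$ and $K=\mathcal V_\gamma^*\mathcal V_\gamma$. Since $K$ is compact, there is a unit vector $f$ with $Kf=s^2f$. We assume

$$
s^2>r(N^{3/4})^2+\sigma^2n^{-1/2}\tag{14}
$$

and prove that $s^2\le r(2N/3)^2+\sigma^2n^{-2}$. Call a quantity *negligible* if it is $O_{A,m}(n^{-A})$ for every $A$.

**Step 1: $f$ is not concentrated.** Put $M=\exp(n^{1/8})$. Given an interval $I_0$, let $I_1$ be its $M|I_0|$-neighbourhood, and let $I_2$ be the $M|I_1|$-neighbourhood of $I_1$. Then $|I_2|\le9M^2|I_0|$.

Let $W$ be $\mathcal U_\gamma$ or $\mathcal T$. By Lemma 6, consecutive operators in the list

$$
1_{I_0}W^*W,\qquad 1_{I_0}W^*1_{I_1}W,\qquad 1_{I_0}W^*1_{I_1}W1_{I_2},\qquad 1_{I_0}W^*1_{I_2}W1_{I_2}
$$

differ in norm by $O(\sigma^2M^{-1/8})$.

A solution with incoming data $(1_{I_2}f,0)$ vanishes below $I_2$. Hence $1_{I_2}W1_{I_2}$ is the corresponding operator for the subrectangle $J\times(I_2\cap I)$ with its induced staircase. Apply (5) on both rectangles. If $|I_2|\le N^{3/4}$, we obtain

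$$
s^2\|1_{I_0}f\|=\|1_{I_0}Kf\|\le r(N^{3/4})^2\|1_{I_2}f\|+C\sigma^2M^{-1/8}.
$$

By (14), $r(N^{3/4})^2\le(1-n^{-1/2})s^2$ and $\sigma^2\le n^{1/2}s^2$. Therefore the function $c(\ell)=\sup_{|I_0|=\ell}\|1_{I_0}f\|$, with the supremum over intervals, satisfies

$$
c(\ell)\le(1-n^{-1/2})\,c(9M^2\ell)+Cn^{1/2}M^{-1/8}\qquad\text{whenever }9M^2\ell\le N^{3/4}.
$$

Start from $\ell=N^{1/2}$ and iterate $k=\lfloor n/(4\log(9M^2))\rfloor\gtrsim n^{7/8}$ times. Since $c\le1$,

$$c(N^{1/2})\le\exp(-kn^{-1/2})+CnM^{-1/8}.$$

So $c(N^{1/2})$ is negligible.

**Step 2: choice of a cut.** Put $d=n^{-3}$. By the pigeonhole principle there is $x_*\in[\frac13,\frac23]$ with

$$
\|1_{[x_*,x_*+d]}\mathcal V_\gamma f\|^2\lesssim\sigma^2n^{-3}.\tag{15}
$$

Cut $R$ at $x_*$ into a left rectangle $R^-$ and a right rectangle $R^+$. Let $\mathcal V^-$ and $\mathcal V^+$ be their $v$-trace operators for the induced staircases. Both have norm at most $r':=r(2N/3)\le\sigma$.

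Use the normal gauge at $x_*$. Let $\phi=u(x_*,\cdot)$, where $(u,v)$ has incoming data $(f,0)$. Then $\|\phi\|\le1$. The function $\mathcal V_\gamma f$ equals $\mathcal V^-f$ to the left of $x_*$ and $\mathcal V^+\phi$ to the right.

By Step 1 and Lemma 6 for $\mathcal T$ on $R^-$, the norm of $\phi$ on any interval of length $N^{1/4}$ is negligible. If $S$ is an interval of length at most $1$, the convolution kernel of $P_S$ is bounded by $\min(1,|y|^{-1})$. Split the convolution at distance $N^{1/4}/2$ and use Cauchy–Schwarz. It follows that

$$
\sup_{|S|\le1}\|P_S\phi\|_{L^\infty(\mathbb R)}\quad\text{is negligible},\tag{16}
$$

where the supremum is over intervals.

**Step 3: frequency splitting.** Put $\mu=n^{-11}$, $\Lambda=n^6$ and $\beta=n^{-34}$. Let $\phi_-$ be the restriction of $P_{(-\infty,-\mu)}\phi$ to $I$. We claim that

$$
\|1_{x\ge x_*+d}\,\mathcal V^+(\phi-\phi_-)\|\lesssim\sigma n^{-3}.\tag{17}
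$$

There are three frequency ranges.

* Frequencies above $\Lambda$ contribute $O(\sigma\Lambda^{-1/2})=O(\sigma n^{-3})$, by Lemma 5(a).
* Frequencies in $[-\mu,\mu]$ contribute $O(\sigma(\mu/d)^{3/8})=O(\sigma n^{-3})$, by Lemma 5(b).
* Divide $(\mu,\Lambda]$ into $O(n^{40})$ intervals of length at most $\beta$, and apply Lemma 5(c) to each. By (16), the $L^\infty$ terms sum to $\sigma$ times a negligible quantity. By orthogonality and Cauchy–Schwarz, the $L^2$ terms sum to $O(\sigma\mu^{-1}\beta n^{20})=O(\sigma n^{-3})$.

This proves (17).

Let $(\tilde u,\tilde v)$ be the backward solution from $\phi_-$ on $R^-$, and put $f_-=\tilde u(0,\cdot)$. Apply the backward forms of the first and third estimates above. They show that $\tilde v$ has norm $O(\sigma n^{-3})$ on the induced staircase and norm $O(n^{-3})$ on the bottom. This solution has incoming data $(f_-,\tilde v(\cdot,y_0))$, so (6) gives

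$$
\|\mathcal V^-f_-\|\lesssim\sigma n^{-3}.\tag{18}
$$

By (4) on $R^-$, we have $\|f_-\|\le\|\phi_-\|$ and

$$\langle f,f_-\rangle=\langle\phi,\phi_-\rangle=\|P_{(-\infty,-\mu)}\phi\|_{L^2(\mathbb R)}^2\ge\|\phi_-\|^2.$$

Consequently $\|f-f_-\|^2+\|\phi_-\|^2\le1$. Combining this with (15), (17) and (18),

$$
\begin{aligned}
s^2&\le\big(r'\|f-f_-\|+C\sigma n^{-3}\big)^2+\big(r'\|\phi_-\|+C\sigma n^{-3}\big)^2+C\sigma^2n^{-3}\\
&\le r'^2+C'\sigma^2n^{-3}.
\end{aligned}
$$

For $N\ge N_0(m)$, the last term is at most $\sigma^2n^{-2}$. ∎

### 2.5. Proof of Theorem 3

**Iteration.** Fix $N_1\ge N_0$, where we may assume $\log N_0\ge4$. Starting from any $N\ge N_1$, apply Proposition 7 repeatedly, always following the branch that attains the maximum, until the area drops below $N_1$.

Each step has an error coefficient $\varepsilon_j$. Either $\varepsilon_j=n^{-1/2}$ and $n$ is multiplied by $3/4$, or $\varepsilon_j=n^{-2}$ and $n$ decreases by $\log(3/2)$. Hence

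$$\sum_j\varepsilon_j\lesssim(\log N_1)^{-1/2}.$$

First take $r=r_1$ and $N_1=N_0$. Then

$$\sigma(N)^2\le\sigma(N_0)^2\prod_j(1-\varepsilon_j)^{-1}\lesssim1+m^2N_0 .$$

So $\sigma\lesssim1$, uniformly in $N$ and in $\delta\le\delta_0$. Now take $r=r_2$. We obtain

$$
\sup_Nr_2(N)^2\le r_2(N_1)^2+C(\log N_1)^{-1/2},\tag{19}
$$

with $C$ independent of $\delta$ and $N_1$.

**The constant field.** Let $F=1$, $a=0$, $b=x$ and $R=[0,L]\times[0,h]$. Extend $f$ by zero and solve for all $y\ge0$ with incoming data $(f,0)$. Take the Laplace transform in $y$, with variable $\zeta$ and $\operatorname{Re}\zeta>0$. Then $(\zeta-ix)\hat v=-im\hat u$ and $\hat u_x=-im\hat v$. Thus

$$
\hat u(L,\zeta)=\Theta(\zeta)\hat f(\zeta),\qquad \Theta(\zeta)=\exp\Big(-m^2\int_0^L\frac{dx}{\zeta-ix}\Big).
$$

The real part of the integral is at most $\pi$, so $|\Theta|\ge\tau:=e^{-\pi m^2}$. By the Paley–Wiener theorem, the multiplier $1/\Theta$ acts on $L^2(0,\infty)$ with norm at most $1/\tau$, and it preserves the functions that vanish on $(0,h)$. Therefore $\|\mathcal Tf\|_{L^2(0,h)}\ge\tau\|f\|$.

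**Choice of constants.** For a $\delta$-admissible $F>0$ in the normal gauge at $0$, we have $|b-x|\le\delta L$. Treat $i(b-x)v$ as a forcing term in (6). This gives

$$\|\mathcal Tf\|\ge(\tau-C\delta|R|)\|f\|.$$

Choose $N_1$ so that the last term in (19) is at most $\tau^2/8$. Then choose $\delta=\delta_*\le\delta_0$ with $C\delta_*N_1\le\tau/2$. By (5), $r_2(N_1)^2\le1-\tau^2/4$. By (19) and (5), on every rectangle,

$$\|\mathcal Tf\|^2\ge\tfrac18\tau^2\|f\|^2.$$

**Conclusion.** Let $\psi$ have incoming data $(f,g)$. Then

$$\|f\|\lesssim\|\mathcal Tf\|\le\|u(x_1,\cdot)\|+\|g\|.$$

Hence $\|\psi\|_*\lesssim\|\psi\|_{BR}$, by (6). Let $\tilde\psi$ be the solution whose traces on $BR$ are $(u,-v)$. For any staircase $\gamma'$,

$$
\|\psi\|_{BR}^2=[\psi,\tilde\psi]_{BR}=[\psi,\tilde\psi]_{\gamma'}\le\|\psi\|_{\gamma'}\|\tilde\psi\|_*\lesssim\|\psi\|_{\gamma'}\|\psi\|_{BR}.
$$

So $\|\psi\|_*\lesssim\|\psi\|_{\gamma'}$. ∎

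## 3. The nonlinear equation on null rectangles

From now on $\psi=(u,v)$ is a solution as in Theorem 1. Put

$$
x=\tfrac{t+z}2,\qquad y=\tfrac{t-z}2,\qquad a=\lambda_1(A_0+A_1),\qquad b=\lambda_1(A_0-A_1),\qquad \kappa=4\lambda_1^2>0.
$$

Then $\psi$ solves (3) with forcing $(\mathcal N_1,\mathcal N_2)$, and $F=b_x-a_y=2\lambda_1E$. By (2) and the equations, $\psi$ has the regularity (R) on every rectangle. In particular, $\|\psi\|_*<\infty$ there.

The last line of (1) gives $\partial_zE=\lambda_1\rho$ and $\partial_tE=-\lambda_1(|u|^2-|v|^2)$. Equivalently,

$$
F_x=\kappa|v|^2,\qquad F_y=-\kappa|u|^2.\tag{20}
$$

By continuity, these identities hold in integrated form on every horizontal and every vertical segment. So $F$ is nondecreasing in $x$ and nonincreasing in $y$.

**Lemma 8.** *Let $\omega=\max_RF-\min_RF$. For any pair $\tilde\psi=(\tilde u,\tilde v)$ with the regularity (R),*

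$$
\kappa\|u\tilde v\|_{L^2(R)}^2\le\omega\|\tilde\psi\|_*^2,\qquad \kappa\|v\tilde u\|_{L^2(R)}^2\le\omega\|\tilde\psi\|_*^2 .
$$

*Proof.* The function $h_s(x)=\sup(\{y_0\}\cup\{y\in I:F(x,y)>s\})$ is nondecreasing in $x$. For fixed $x$, the monotone substitution $s=F(x,y)$ gives

$$
\kappa\int_I|u|^2|\tilde v|^2dy=\int_I(-F_y)|\tilde v|^2dy\le\int_{\min_RF}^{\max_RF}|\tilde v(x,h_s(x))|^2ds .
$$

Approximate $h_s$ uniformly by nondecreasing step functions. Since $\tilde v$ is continuous in $y$ for almost every $x$, Fatou's lemma gives $\int_J|\tilde v(x,h_s(x))|^2dx\le\|\tilde\psi\|_*^2$. Integrating the display in $x$ proves the first bound. The second is symmetric. ∎

**Proposition 9.** *For each $F_*\ne0$ there are $\eta\in(0,|F_*|/2)$ and $C$, depending only on $F_*$, $m$ and the $\lambda_j$, such that the following hold on every rectangle where $|F-F_*|\le\eta$.*

*(a) $\|\psi\|_*\le C\|\psi\|_{\gamma'}$ for every staircase $\gamma'$.*

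*(b) $\|uv\|_{L^2(R)}\le C$.*

*(c) Let $\psi^{\rm lin}$ solve (3) with the same $a,b$ and with incoming data $(u(x_0,\cdot),0)$. Then*

$$\|u(x_1,\cdot)-u^{\rm lin}(x_1,\cdot)\|_{L^2(I)}\le\|v(\cdot,y_0)\|_{L^2(J)}+C\|uv\|_{L^2(R)}.$$

*Proof.* Dilating both variables replaces $(m,F)$ in (3) by $(m|F_*|^{-1/2},F/|F_*|)$. By monotonicity, the new field is $2\eta/|F_*|$-admissible. So for small $\eta$, Theorem 3 and Lemma 4 apply with the new mass.

Let $\tilde\psi$ solve (3). Then

$$\partial_x(u\bar{\tilde u})+\partial_y(v\bar{\tilde v})=\mathcal N_1\bar{\tilde u}+\mathcal N_2\bar{\tilde v}=:\mathcal E,$$

and $|\mathcal E|\le C|uv|(|v\tilde u|+|u\tilde v|)$. Apply Lemma 8, first to $\tilde\psi$ and then to $\psi$. This gives

$$
\|\mathcal E\|_{L^1(R)}\le C\eta^{1/2}\|uv\|_{L^2(R)}\|\tilde\psi\|_*\le C\eta\|\psi\|_*\|\tilde\psi\|_* .\tag{21}
$$

(a) Given $\gamma$, choose $\tilde\psi$ with traces $(u,-v)$ on $\gamma$. Theorem 3 gives $\|\tilde\psi\|_*\le C\|\psi\|_\gamma$. By Green's formula between $\gamma$ and $\gamma'$,

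$$
\|\psi\|_\gamma^2=[\psi,\tilde\psi]_\gamma\le|[\psi,\tilde\psi]_{\gamma'}|+\|\mathcal E\|_{L^1(R)}\le C\big(\|\psi\|_{\gamma'}+\eta\|\psi\|_*\big)\|\psi\|_\gamma .
$$

Hence $\|\psi\|_*\le C\|\psi\|_{\gamma'}+C\eta\|\psi\|_*$. For small $\eta$, the last term can be absorbed.

(b) By (20), $\kappa\|\psi\|_{BR}^2\le4\eta$. Now use (a) and Lemma 8.

(c) Let $\tilde\psi$ be the backward solution from a unit vector $\phi$. Then $\|\tilde v(\cdot,y_0)\|\le1$ by (4), and $\|\tilde\psi\|_*\le C$ by Theorem 3. Green's formula on $R$ gives

$$\langle u(x_1,\cdot)-u^{\rm lin}(x_1,\cdot),\phi\rangle=\langle v(\cdot,y_0),\tilde v(\cdot,y_0)\rangle+\iint_R\mathcal E.$$

The first inequality in (21) finishes the proof. ∎

**Corollary 10.** *For each $F_*\ne0$ there are $\varepsilon_0>0$ and $C_1$ with the following property, for every rectangle $R$. If $|F-F_*|\le\varepsilon\le\varepsilon_0$ on one of the paths $LT$ and $BR$, then $|F-F_*|\le C_1\varepsilon$ on $R$.*

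*Proof.* Assume first that $|F-F_*|\le\eta$ on $R$. By (20), $\kappa\|\psi\|_{\gamma'}^2\le4\varepsilon$ for the given path $\gamma'$. By Proposition 9(a) and (20), $F$ varies by at most $C\varepsilon$ on each of the four sides. Its extrema are attained at corners, so $|F-F_*|\le C_1\varepsilon$ on $R$, for some $C_1\ge1$.

Now choose $\varepsilon_0$ with $C_1\varepsilon_0<\eta$. To remove the extra assumption, expand a rectangle homothetically from the corner of $\gamma'$ until it fills $R$. The hypothesis holds for each of these rectangles. By continuity and the bound just proved, $\max|F-F_*|$ never reaches $\eta$. ∎

## 4. Proof of Theorem 1

System (1) is invariant under $(u,v,A_\mu)\mapsto(\bar u,\bar v,A_\mu)(-t,-z)$, so it suffices to treat $t\to+\infty$. It is also invariant under the spatial reflection

$$(u,v,A_0,A_1)\mapsto(v,u,A_0,-A_1)(t,-z).$$

This reflection replaces $F(x,y)$ by $-F(y,x)$ and exchanges the assertions for $u$ and $v$.

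Let $F_{\min}$ and $F_{\max}$ be the limits of $2\lambda_1E(0,z)$ as $z\to-\infty$ and $z\to+\infty$. By the Gauss law,

$$F_{\max}-F_{\min}=\kappa Q/2.$$

By monotonicity, $F(x,y)$ lies between the initial values $F(-y,y)$ and $F(x,-x)$. Hence $F_{\min}\le F\le F_{\max}$, and the limits

$$
F_R(y)=\lim_{x\to\infty}F(x,y),\qquad F_L(x)=\lim_{y\to\infty}F(x,y)
$$

exist. The function $F_R$ is nonincreasing with $F_R(-\infty)=F_{\max}$. The function $F_L$ is nondecreasing with $F_L(-\infty)=F_{\min}$. Moreover $F_L(x)\le F(x,y)\le F_R(y)$.

### 4.1. No charge concentrates or remains inside the cone

**Lemma 11.** *The functions $F_R$ and $F_L$ are continuous, and $F_R(+\infty)=F_L(+\infty)$.*

*Proof.* Let $y_*\in(-\infty,+\infty]$, and suppose that the left limit $F_*=F_R(y_*-)$ is nonzero. For small $\varepsilon>0$, choose $y_0<y_*$ with $F_R(y_0)<F_*+\varepsilon$, and then $x_0$ with $F(x_0,y_0)>F_*-\varepsilon$.

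For any $y_1\in(y_0,y_*)$ there is $x_1>x_0$ with $F(x_1,y_1)>F_*-\varepsilon$. By monotonicity, $|F-F_*|\le\varepsilon$ on the path $BR$ of $[x_0,x_1]\times[y_0,y_1]$. Corollary 10 gives

$$
F(x_0,y_1)\ge F_*-C_1\varepsilon\qquad\text{for all }y_1\in(y_0,y_*).\tag{22}
$$

*Equality of the limits.* Suppose $F_R(+\infty)\ne0$. Take $y_*=+\infty$ in (22), and let $y_1\to\infty$ and then $\varepsilon\to0$. This gives $F_L(+\infty)\ge F_R(+\infty)$, hence equality. If $F_L(+\infty)\ne0$, use the reflection. If both limits vanish, they are equal.

*Continuity.* The function $F_R=\sup_xF(x,\cdot)$ is lower semicontinuous and nonincreasing, hence right-continuous. Fix $y_*\in\mathbb R$. We must show that $F_R(y_*-)\le F_R(y_*)$.

If $F_R(y_*-)\ne0$, let $y_1\uparrow y_*$ in (22), and then let $\varepsilon\to0$.

Suppose instead that $F_*:=F_R(y_*)\ne0$. Choose $x_0$ with $F(x_0,y_*)>F_*-\varepsilon$, and then $y_0<y_*$ with $F(x_0,y_0)<F_*+\varepsilon$. For every $x_1>x_0$, we have $|F-F_*|\le\varepsilon$ on the path $LT$ of $[x_0,x_1]\times[y_0,y_*]$. Corollary 10 gives $F(x_1,y_0)\le F_*+C_1\varepsilon$. Letting $x_1\to\infty$, we get $F_R(y_*-)\le F_*+C_1\varepsilon$, and $\varepsilon$ is arbitrary.

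In the remaining case both values are zero. So $F_R$ is continuous, and by reflection so is $F_L$. ∎

### 4.2. Local convergence of the profile

In null coordinates, put

$$
q(x,y)=\int_{-y}^xF\,dx',\qquad \Phi(x,y)=\int_{-y}^x\Big(a-\frac{m^2q}{1+q^2}\Big)dx',\qquad w=e^{-i\Phi}u .
$$

Then $w(t-y,y)$ is the first expression in Theorem 1, evaluated at $z=-2y$. The set $O=\{y:F_R(y)\ne0\}$ is open, by Lemma 11.

**Lemma 12.** *There is a function $U_0$ on $O$ such that $w(x,\cdot)\to U_0$ as $x\to\infty$, and $w(t-\cdot,\cdot)\to U_0$ as $t\to\infty$, both in $L^2_{\rm loc}(O)$.*

*Proof.* Fix $y_*\in O$ and put $F_*=F_R(y_*)$. By Lemma 11 and monotonicity, there are a neighbourhood $I=[y_0,y_1]$ of $y_*$ and a number $x_0$ such that $|F-F_*|\le\eta$ on the half-strip $\Pi=[x_0,\infty)\times I$. By Proposition 9(b) and (20),

$$
uv\in L^2(\Pi),\qquad \sup_{y\in I}\int_{x_0}^\infty|v|^2dx<\infty,\qquad \sup_{x\ge x_0}\int_I|u|^2dy<\infty.\tag{23}
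$$

For $X\ge x_0$, let $(u^X,v^X)$ solve the linear system (3) on $[X,\infty)\times I$ with incoming data $(u(X,\cdot),0)$. Put

$$p=\operatorname{sgn}(F_*)|F_*|^{1/2}+\int_X^xF\,dx'.$$

We claim that

$$
\exp\Big(-i\int_X^x\big(a-m^2/p\big)\,dx'\Big)\,u^X(x,\cdot)
$$

converges in $L^2(I)$ as $x\to\infty$. Perform a translation, a dilation, a gauge change and, if $F_*<0$, a conjugation. This puts us in the setting of Lemma 4, and (8) proves convergence for data that are smooth in the new gauge. The maps $u^X(X,\cdot)\mapsto u^X(x,\cdot)$ are linear contractions, so convergence for all $L^2$ data follows by density.

For fixed $y$, the difference $p-q$ is independent of $x$, and $|p|$ grows linearly in $x$. Hence

$$\frac1p-\frac q{1+q^2}=O(x^{-2}).$$

So the phase in the claim differs from $\Phi$ by a function with a finite limit for each $y$. By dominated convergence, $e^{-i\Phi}u^X(x,\cdot)$ converges in $L^2(I)$.

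Proposition 9(c) now gives

$$
\limsup_{x,x'\to\infty}\|w(x,\cdot)-w(x',\cdot)\|_{L^2(I)}\le2\|v(\cdot,y_0)\|_{L^2(X,\infty)}+2C\|uv\|_{L^2([X,\infty)\times I)} .
$$

By (23), the right side tends to zero as $X\to\infty$. Thus $w(x,\cdot)$ converges in $L^2(I)$.

It remains to pass to time slices. For large $x$, uniformly for $y\in I$,

$$|w_x|\le m|v|+C|v||uv|+C|u|/x.$$

Let $J^t=[t-y_1,t-y_0]$. By Cauchy–Schwarz and (23),

$$
\|w(t-\cdot,\cdot)-w(t-y_1,\cdot)\|_{L^2(I)}\le C\big(\|v\|_{L^2(J^t\times I)}+\|uv\|_{L^2(J^t\times I)}+t^{-1}\big),
$$

where $C$ may depend on $I$. The right side tends to zero, since $v$ and $uv$ belong to $L^2(\Pi)$. ∎

### 4.3. Global convergence

Extend $U_0$ by zero outside $O$. For $[y_0,y_1]\subset O$, Lemma 12 and (20) give

$$\kappa\int_{y_0}^{y_1}|U_0|^2dy=F_R(y_0)-F_R(y_1).$$

The function $F_R$ is continuous and monotone, and it is constant on $\mathbb R\setminus O$, which is an interval or empty. Therefore

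$$\kappa\|U_0\|^2=F_{\max}-F_R(+\infty).$$

By reflection, the phase-corrected $v$ converges in $L^2_{\rm loc}(\{F_L\ne0\})$ to a function $V_0$. Extending it by zero, we have

$$\kappa\|V_0\|^2=F_L(+\infty)-F_{\min}.$$

Add the two identities and use Lemma 11 and conservation of charge. For every $t$,

$$
\|U_0\|^2+\|V_0\|^2=\frac Q2=\int|u(t-y,y)|^2dy+\int|v(x,t-x)|^2dx .\tag{24}
$$

Given $\varepsilon>0$, choose compact subsets of $\{F_R\ne0\}$ and $\{F_L\ne0\}$ outside which $(U_0,V_0)$ has squared norm less than $\varepsilon$. On these sets the corrected solution converges strongly. By (24), its squared norm outside them is less than $2\varepsilon$ for large $t$. So the convergence holds in $L^2(\mathbb R)$.

Theorem 1 follows, with $U(z)=U_0(-z/2)$ and $V(z)=V_0(z/2)$. ∎

**Proof of Corollary 2.** The curves $t\mapsto|u(t,\cdot+t)|^2$ and $t\mapsto|v(t,\cdot-t)|^2$ are continuous in $L^1(\mathbb R)$. By Theorem 1 they have limits as $t\to\pm\infty$. Their ranges are therefore precompact in $L^1$, hence tight and uniformly integrable. This proves parts 1 and 2.

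Since $E(t,z)$ lies between $E(0,z-t)$ and $E(0,z+t)$, the limit $E(t,-\infty)$ is independent of $t$. Thus

$$E(t,z)=E(0,-\infty)+\lambda_1\int_{-\infty}^z\rho(t,z')\,dz',$$

and part 3 follows from the $L^1$ convergence. ∎

## References

1. T. Candy, *Global existence for an $L^2$ critical nonlinear Dirac equation in one dimension*, Adv. Differential Equations 16 (2011), 643–666.
2. T. Candy, S. Herr, K. Nakanishi, *Global existence and scattering of large solutions of the cubic Dirac equation*, arXiv:2611.27672.
3. T. Candy, H. Lindblad, *Long range scattering for the cubic Dirac equation on $\mathbb R^{1+1}$*, arXiv:1606.08397.
4. J. M. Chadam, *Global solutions of the Cauchy problem for the (classical) coupled Maxwell–Dirac equations in one space dimension*, J. Funct. Anal. 13 (1973), 173–184.
5. J.-M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973), 251–270.
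6. V. Delgado, *Global solutions of the Cauchy problem for the (classical) coupled Maxwell–Dirac and other nonlinear Dirac equations in one space dimension*, Proc. Amer. Math. Soc. 69 (1978), 289–296.
7. V. Enss, *Asymptotic completeness for quantum mechanical potential scattering I*, Comm. Math. Phys. 61 (1978), 285–291.
8. R. T. Glassey, J. M. Chadam, *Properties of the solutions of the Cauchy problem for the (classical) coupled Maxwell–Dirac equations in one space dimension*, Proc. Amer. Math. Soc. 43 (1974), 373–378.
9. S. Herr, M. Ifrim, M. Spitz, *Modified scattering for the three dimensional Maxwell–Dirac system*, arXiv:2406.02460.
10. S. Herr, C. Maulén, C. Muñoz, *Decay of solutions of nonlinear Dirac equations*, arXiv:2503.05410.
11. H. Huh, *Global charge solutions of Maxwell–Dirac equations in $\mathbb R^{1+1}$*, J. Phys. A 43 (2010), 445206.
12. H. Huh, *Global solutions to Gross–Neveu equation*, Lett. Math. Phys. 103 (2013), 927–931.
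13. H. Huh, B. Moon, *Low regularity well-posedness for Gross–Neveu equations*, Commun. Pure Appl. Anal. 14 (2015), 1903–1913.
14. S. Selberg, *Global existence in the critical space for the Thirring and Gross–Neveu models coupled with the electromagnetic field*, arXiv:1707.02719.
15. S. Selberg, A. Tesfahun, *Sharp ill-posedness for the Maxwell–Dirac equations in one space dimension*, arXiv:1901.08409.
16. S. Selberg, A. Tesfahun, *Ill-posedness of the Thirring model below the critical regularity*, arXiv:1906.02251.
17. Y. Zhang, Q. Zhao, *Global solution to nonlinear Dirac equation for Gross–Neveu model in $1+1$ dimensions*, Nonlinear Anal. 118 (2015), 82–96.
18. Y. Zhang, Q. Zhao, *Large time behavior of solution to nonlinear Dirac equation in $1+1$ dimensions*, arXiv:1707.08881.
19. C. He, J. Liu, C. Qu, *Massive Thirring model: inverse scattering and soliton resolution*, arXiv:2307.15323.
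20. Y. Cho, K. Lee, *The global dynamics for the Maxwell–Dirac system*, arXiv:2406.18887.
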